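\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{Anosov diffeomorphisms: pinching and codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\arr}{\longrightarrow}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{examp}{Example}[section]

\begin{document}

\begin{abstract}
A transitive Anosov diffeomorphism is known to be conjugate to an
infra-nilmanifold automorphism if its unstable bundle is
one-dimensional, or if its spectrum is pinched. We prove a theorem
containing both statements: pinching is needed only after a dominating
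one-dimensional unstable direction has been discarded. The expansion in
that direction may be arbitrarily strong and arbitrarily uneven.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In~\cite{nek:metric} V.~Nekrashevych attached to every hyperbolic
groupoid a family of \emph{hyperbolic metrics} and a Patterson-Sullivan
measure. An Anosov diffeomorphism gives a pair of such groupoids, and
the metrics then live on its stable and unstable leaves. Their
exponents are invariants of topological conjugacy.
In~\cite{nek:smale} he applied these exponents to the main open problem
about Anosov diffeomorphisms, which goes back to S.~Smale and
J.~Franks~\cite{smale,franks}: is each of them conjugate to an affine
automorphism of an infra-nilmanifold? See~\cite{brownshi,zhang} for
recent discussions.

The answer is positive if the manifold is an
infra-nilmanifold~\cite{franks,manning}. There are two classical
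criteria that assume nothing about the manifold and involve only
dimensions and rates. The first is the theorem of Franks and
S.~Newhouse~\cite{franks,newhouse}, in which the unstable bundle is
one-dimensional. The second is the theorem of M.~Brin and
A.~Manning~\cite{brin,brinmanning} on pinched spectrum. In the form
given to it in~\cite{nek:smale}, it requires
\begin{equation}\label{eq:pinch}
\frac{a_0}{a_1}+\frac{b_0}{b_1}>1,
\end{equation}
where $[a_0,a_1]$ contains all the exponents of expansion and
$[b_0,b_1]$ contains all the exponents of contraction. Neither criterion
implies the other. We show that, for transitive maps, they are the two
extreme cases of one theorem.

\begin{theorem}\label{th:main}
Let $f$ be a transitive $C^1$ Anosov diffeomorphism of a closed
connected manifold $M$. Suppose that its unstable bundle has a dominated
splitting $E^u=E^w\oplus E^{uu}$, where $E^{uu}$ is the stronger bundle
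and $\dim E^{uu}\le 1$. Suppose that there are $C>0$, $0<a_0\le a_1$ and
$0<b_0\le b_1$ such that, for all $n\ge 0$ and all unit vectors $v$,
\begin{align*}
C^{-1}e^{a_0n}&\le\|Df^nv\| &&\text{if } v\in E^u,\\
\|Df^nv\|&\le Ce^{a_1n} &&\text{if } v\in E^w,\\
C^{-1}e^{b_0n}&\le\|Df^{-n}v\|\le Ce^{b_1n} &&\text{if } v\in E^s.
\end{align*}
If~\eqref{eq:pinch} holds, then $f$ is topologically conjugate to a
hyperbolic affine automorphism of an infra-nilmanifold.
\end{theorem}

For $E^{uu}=0$ this is the pinching theorem. For $E^w=0$ we can take
$a_1=a_0$, and get the codimension one theorem of Franks. In general no
upper bound is imposed on $E^{uu}$, and no bundle is assumed to be
integrable. The hypotheses are $C^1$-open.

The first new case is codimension two. A transitive Anosov
diffeomorphism whose two-dimensional unstable bundle has a dominated
splitting is algebraic, up to conjugacy, as soon as the weaker expansion
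rate is close enough to a constant. This class contains non-toral maps
for which the classical pinching condition fails by as much as one
likes, see Example~\ref{ex:heis}.

This is a partial result on the problem of Smale and Franks. We do not
treat non-transitive maps, nor two discarded directions, where the
transverse measure that we construct would control area but not length.

The proof combines several known ideas. Lemma~\ref{lem:distortion} is
Brin's estimate~\cite{brin}, applied to a restricted class of paths.
The alternative of Section~\ref{s:foliation} is modeled on the theory of
accessibility classes with one-dimensional center~\cite{hhu}. Completing
a holonomy by means of a transverse measure is the method of
K.~Hiraide~\cite{hiraide}. Reduction to polynomial growth is used
in~\cite{brinmanning,hammerlindl}. The new point is how they fit
together. Pinching of $E^w$ alone either settles the problem, or
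produces a codimension one foliation whose leaves have polynomial
growth. In the second case J.~Plante's theorem gives a transverse
measure, and the measure replaces the missing estimate on $E^{uu}$.

\subsection*{Overview of the paper}

Section~\ref{s:prelim} fixes notation and restates the hypotheses so
that $a_0$ and $b_0$ may be exponents of hyperbolic metrics. In
Section~\ref{s:slow} we define slow paths and show that their holonomy
is complete. In Section~\ref{s:foliation} we prove that slow paths
either connect every unstable leaf, or foliate it in codimension one.
Section~\ref{s:growth} describes the product structure and the growth of
the leaves swept out by slow paths. In Section~\ref{s:measure} we
construct the transverse measure and prove
Theorem~\ref{th:general}, which contains Theorem~\ref{th:main}.

\section{Anosov diffeomorphisms}\label{s:prelim}

\subsection{Leaves and rectangles}

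We work on the universal cover $\wM$, with deck group
$\Gamma=\pi_1(M)$, and denote a lift of $f$ by the same letter. The
stable and unstable leaves $W^s(x)$, $W^u(x)$ are homeomorphic to
Euclidean spaces. Since $f$ is transitive, every stable leaf is dense in
$M$. See~\cite{kh} for these facts. We use an adapted Riemannian metric,
so that $f$ does not increase distances in stable leaves and $f^{-1}$
does not increase distances in unstable leaves.

A path in a stable or unstable leaf is called \emph{stable} or
\emph{unstable}, and its diameter is measured inside the leaf. The
letters $C$ and $c$ denote positive constants that may change from line
to line.

\begin{defi}
A \emph{rectangle} is a continuous map $\Phi$ from a product of two
segments to $\wM$ whose \emph{horizontal} paths $\Phi(\cdot,t)$ are
unstable and whose \emph{vertical} paths $\Phi(s,\cdot)$ are stable. The
top side of $\Phi$ is the \emph{transport} of the bottom side along the
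left side.
\end{defi}

By the local product structure, a rectangle is determined by one
horizontal and one vertical path. Moreover, we can fix $\eps>0$ with the
following property.
\begin{enumerate}
\item[(LP)] An unstable path and a stable path of diameters at most
$\eps$ that have a common point are a horizontal and a vertical path of
a rectangle. For every $\eta>0$ there is $\delta>0$ such that, if one of
the two has diameter at most $\delta$, then all paths of the rectangle
parallel to it have diameter at most $\eta$.
\end{enumerate}

\begin{lemma}\label{lem:closed}
If one horizontal path of a rectangle is closed, then all of them are.
The same holds for vertical paths. In particular, if two rectangles have
the same left side, and their bottom sides have the same end, then they
have the same right side.
\end{lemma}

\begin{proof}
The set of $t$ for which $\Phi(\cdot,t)$ is a loop is closed. It is also
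open: unstable leaves are simply connected, so the holonomy of the
unstable foliation along a loop is the identity germ. For the last
statement, glue the two rectangles along their left side.
\end{proof}

\subsection{Coarse length and hyperbolic metrics}

The \emph{coarse length} $|\tau|$ of a stable or unstable path is the
least number of subpaths of diameter at most $\eps$ into which it can be
cut. It is finite, at least $1$, subadditive under concatenation, and
does not increase when we pass to a subpath. By uniform continuity, the
coarse lengths of all horizontal and vertical paths of a given rectangle
are bounded.

\begin{defi}
A number $a>0$ is a \emph{lower unstable exponent} if there is $c>0$
such that $|f^{-n}\tau|=1$ for every unstable path $\tau$ with
$|\tau|\le ce^{an}$. \emph{Lower stable exponents} are the lower
unstable exponents of $f^{-1}$.
\end{defi}

If $\|Df^nv\|\ge C^{-1}e^{an}\|v\|$ on $E^u$, then $a$ is a lower
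unstable exponent. So is the exponent $a$ of any hyperbolic metric on
the unstable plaques, in the sense of~\cite{nek:metric}. Such a metric
is comparable to $e^{-a\ell(x,y)}$, where $\ell(x,y)$ is the last time
at which the orbits of $x$ and $y$ are $\eps$-close. In this metric
$f^{-n}\tau$ consists of $|\tau|$ pieces of diameter at most $Ce^{-an}$,
and it remains to apply the triangle inequality.

\begin{lemma}\label{lem:lower}
Let $a$ be a lower unstable exponent. For all unstable paths $\tau$ and
all $n\ge 0$,
\[|\tau|\le C\bigl(1+e^{-an}|f^n\tau|\bigr).\]
For every $\eta>0$ there is $C_\eta$ such that $f^{-n}\tau$ has diameter
at most $\eta$ whenever $n\ge a^{-1}\ln|\tau|+C_\eta$.
\end{lemma}

\begin{proof}
If $ce^{an}\ge 1$, group the pieces of $f^n\tau$ into blocks of
$\lfloor ce^{an}\rfloor$ and apply $f^{-n}$. Otherwise $n$ is bounded,
and we use $|\tau|\le|f^n\tau|$. The second statement follows from the
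definition and uniform contraction.
\end{proof}

\subsection{Standing assumptions}

Fix $0<a_0\le a_1$ and $0<b_0\le b_1$.

\begin{defi}
The \emph{norms} of an unstable path $\sigma$ and of a stable path
$\gamma$ are
\[\|\sigma\|=\sup_{n\ge 0}e^{-a_1n}|f^n\sigma|,\qquad
\|\gamma\|=\sup_{n\ge 0}e^{-b_1n}|f^{-n}\gamma|.\]
A path is \emph{slow} if its norm is finite.
\end{defi}

Slow paths need not be rectifiable. The norm is at least the coarse
length, is subadditive, and does not increase when we pass to a subpath.
Images of slow paths under $f^{\pm1}$ and $\Gamma$ are slow, and
\[\|f^{-1}\sigma\|\le\|\sigma\|,\qquad \|f\gamma\|\le\|\gamma\|.\]

From now on $f$ is transitive, and we assume the following.
\begin{enumerate}
\item[(A1)] $a_0$ is a lower unstable exponent, and $b_0$ is a lower
stable exponent.
\item[(A2)] Any two points of a stable leaf at distance at most $\eps$
are joined by a stable path of norm at most $C$.
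\item[(A3)] There is a dominated splitting $E^u=E^w\oplus E^{uu}$ with
$\dim E^{uu}\le 1$ and $\|Df^n|_{E^w}\|\le Ce^{a_1n}$.
\item[(A4)] Inequality~\eqref{eq:pinch} holds.
\end{enumerate}
The hypotheses of Theorem~\ref{th:main} imply (A1)--(A4). Only (A3)
refers to the smooth structure.

By (A3), a $C^1$ path of length $l$ tangent to $E^w$ has norm at most
$C(1+l)$. The path in (A2) can be taken of arbitrarily small diameter if
its ends are close enough: join their images under $f^{-n}$ and apply
$f^n$. If $\dim E^{uu}=1$, then $E^{uu}$ is tangent to an invariant
foliation by lines, contained in the unstable leaves~\cite{hps}. We call
them the \emph{strong} leaves.

\subsection{Two known theorems}

We say that $f$ has \emph{global product structure} if every stable leaf
of $\wM$ meets every unstable leaf in exactly one point. The next
statement follows from Gromov's theorem on groups of polynomial
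growth~\cite{gromov} and~\cite[Theorem~1.2]{nek:smale}. Compare
also~\cite{brinmanning,hammerlindl}.

\begin{theorem}\label{th:known}
If an Anosov diffeomorphism has global product structure and $\pi_1(M)$
has polynomial growth, then it is topologically conjugate to a
hyperbolic affine automorphism of an infra-nilmanifold.
\end{theorem}

A leaf of a foliation of a compact manifold has \emph{polynomial growth}
if, for a finite regular atlas, the number of plaques reached from a
given one by chains of $D$ plaques is bounded by a polynomial in $D$.

\begin{theorem}[Plante~\cite{plante}]\label{th:plante}
If a $C^0$ foliation of a compact manifold has a leaf of polynomial
growth, then it has a non-zero holonomy invariant transverse measure,
finite on compact transversals.
\end{theorem}

The measure is a limit of normalized counting measures, so no smoothness
is involved.

\section{Slow paths}\label{s:slow}

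Put
\[\theta=\frac{a_1-a_0}{b_0},\qquad\theta'=\frac{b_1-b_0}{a_0}.\]
Inequality~\eqref{eq:pinch} is equivalent to $\theta\theta'<1$.

\begin{lemma}\label{lem:distortion}
Suppose that the horizontal paths of a rectangle have coarse length at
most $R$, and its vertical paths have coarse length at most $R'$. Then
any two horizontal paths $\sigma,\sigma'$ and any two vertical paths
$\gamma,\gamma'$ satisfy
\[\|\sigma'\|\le C(R')^{\theta}\|\sigma\|,\qquad
\|\gamma'\|\le CR^{\theta'}\|\gamma\|.\]
In particular, a transport of a slow path is slow.
\end{lemma}

\begin{proof}
Let $\Phi$ be the rectangle. By Lemma~\ref{lem:lower} for $f^{-1}$,
there is $n\ge 0$ with $e^{b_0n}\le CR'$ such that the vertical paths of
$f^m\Phi$ have diameter at most $\eps$ for all $m\ge n$. Let $\delta$
correspond to $\eta=\eps$ in (LP). Fix $k$, independent of $\Phi$, such
that $f^{-k}$ takes unstable paths of diameter at most $\eps$ to paths
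of diameter at most $\delta$.

Let $m\ge n$. The path $f^m\sigma$ can be cut into $|f^{m+k}\sigma|$
pieces of diameter at most $\delta$. By (LP), the corresponding pieces
of $f^m\sigma'$ have diameter at most $\eps$. Hence
\[|f^m\sigma'|\le|f^{m+k}\sigma|\le Ce^{a_1m}\|\sigma\|.\]
For $m<n$, this bound at time $n$ and Lemma~\ref{lem:lower} give
\[|f^m\sigma'|\le C\bigl(1+e^{-a_0(n-m)}e^{a_1n}\|\sigma\|\bigr)
\le Ce^{a_1m}e^{(a_1-a_0)n}\|\sigma\|.\]
Since $e^{(a_1-a_0)n}\le C(R')^\theta$, the first inequality follows.
The second is obtained by replacing $f$ with $f^{-1}$.
\end{proof}

\begin{proposition}\label{pr:square}
There is $\kappa>0$ with the following property. Let $D$ be a positive
integer, and let $\Phi:[0,D]^2\arr\wM$ be a rectangle. Suppose that the
restriction of $\Phi$ to each strip $[i-1,i]\times[0,D]$ has a
horizontal path of norm at most $N$, and its restriction to each strip
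$[0,D]\times[i-1,i]$ has a vertical path of norm at most $N$. Then all
horizontal and vertical paths of $\Phi$ have norm at most
$C(DN)^\kappa$.
\end{proposition}

\begin{proof}
Let $R$ and $R'$ be the largest coarse lengths of the horizontal and of
the vertical paths of $\Phi$. Apply Lemma~\ref{lem:distortion} to each
strip and add the results. Every horizontal path has norm at most
$CDN(R')^\theta$, and every vertical path has norm at most
$CDNR^{\theta'}$. In particular,
\[R\le CDN(R')^\theta,\qquad R'\le CDNR^{\theta'}.\]
Both numbers are finite and $\theta\theta'<1$, so
\[R\le(CDN)^{\frac{1+\theta}{1-\theta\theta'}},\qquad
R'\le(CDN)^{\frac{1+\theta'}{1-\theta\theta'}}.\]
Substitute these bounds into the estimates of the norms.
\end{proof}

\begin{proposition}\label{pr:complete}
A slow unstable path and a slow stable path with a common endpoint are
two sides of a rectangle. All horizontal and vertical paths of this
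rectangle are slow.
\end{proposition}

\begin{proof}
Let $\sigma(0)=\gamma(0)$. For every $A$ there is $\delta_A>0$ such that
an unstable path of coarse length at most $A$ can be transported along
any stable path of diameter at most $\delta_A$. To see this, apply (LP)
to its pieces one after another.

Suppose that the rectangle $\Phi$ has been constructed on
$[0,1]\times[0,t]$. Proposition~\ref{pr:square} with $D=1$ bounds
$|\Phi(\cdot,t)|$ by a number $A$ that depends only on $\|\sigma\|$ and
$\|\gamma\|$. As $\gamma$ is uniformly continuous, $\Phi$ extends by a
step in $t$ that does not depend on $t$. Finitely many steps complete
the rectangle. The last assertion is Lemma~\ref{lem:distortion}.
\end{proof}

\section{The slow foliation}\label{s:foliation}

\begin{defi}
An open subset of an unstable leaf is \emph{accessible} if any two of
its points are joined by slow paths, with norms bounded independently of
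the points.
\end{defi}

If $E^{uu}=0$, then every unstable ball is accessible. Suppose that
$\dim E^{uu}=1$. Every point is the center of a $C^1$ chart of its
unstable leaf with coordinates $(u,v)\in\R^m\times\R$, $|u|<1$, $|v|<3$,
in which
\begin{itemize}
\item $E^w$ is given by $dv=\omega(u,v)\,du$, where $\omega$ is
continuous and $\|\omega\|\le 1/10$;
\item vectors of $E^{uu}$ satisfy $|du|\le|dv|/10$.
\end{itemize}
The sizes and the distortions of these charts can be chosen uniform.

A \emph{lift} from a point $p$ is a $C^1$ path that starts at $p$, is
tangent to $E^w$, and projects to a straight segment of the $u$-ball. It
is a solution of a scalar differential equation with continuous
right-hand side, so it need not be unique. Along a lift $v$ changes by
at most $1/5$, and the norm of a lift is at most $C$. If $|v(p)|<2$,
then lifts of all segments exist, and the ends of the lifts of a given
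segment form a compact interval (Peano's theorem, see~\cite{hartman}).

\begin{lemma}\label{lem:funnel}
Suppose that a slow path in the region $|v|<2$ of a chart has distinct
ends with the same coordinate $u$. Then there is a non-empty accessible
open set.
\end{lemma}

\begin{proof}
Let $\sigma$ be the path, with ends $(u_0,v_0)$ and $(u_0,v_1)$. Let
$I(s)$ be the set of the coordinates $v$ of the ends of the lifts from
$\sigma(s)$ that end above $u_0$. Each $I(s)$ is a non-empty compact
interval, $I(0)=\{v_0\}$, and $I(1)=\{v_1\}$. By the Arzel\`a-Ascoli
theorem the set $\{(s,v):v\in I(s)\}$ is compact. It projects onto
$[0,1]$ with connected fibers, so it is connected. Hence
$\bigcup_sI(s)$ contains the interval $J$ between $v_0$ and $v_1$.

Thus every point of $\{u_0\}\times J$ is joined to $\sigma(0)$ by a path
of norm at most $\|\sigma\|+C$. From every point near the middle of this
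interval there is a lift ending in it, since $\omega$ is bounded. So a
neighborhood of the middle point is accessible.
\end{proof}

\begin{proposition}\label{pr:Q}
The unstable leaves are subdivided by a $C^0$ foliation $\cQ$, invariant
under $f$, $\Gamma$, and stable holonomy, with the following properties.
\begin{enumerate}
\item Every slow unstable path lies in a leaf of $\cQ$.
\item There is $N$ such that, for every $\eta>0$, any two sufficiently
close points of a plaque of $\cQ$ are joined by a slow path of norm at
most $N$ and diameter at most $\eta$. How close they must be depends
only on $\eta$.
\item Either $\cQ=W^u$, or $\cQ$ has codimension one in $W^u$ and the
strong leaves are topologically transverse to it.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose at first that there is a non-empty accessible open set $U$. We
take $\cQ=W^u$, and only (2) needs a proof.

Let $y\in\wM$. Stable leaves are dense in $M$. So, after replacing $U$
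by a $\Gamma$-translate, we find by (A2) a slow stable path $\gamma$
from a point $x\in U$ to $y$. For $w$ near $y$ in $W^s(y)$, let
$\gamma_w$ be $\gamma$ followed by a short slow path from $y$ to $w$.
The holonomies $h_w$ along these paths are defined on a common
neighborhood $U'\subset U$ of $x$, and $(q,w)\mapsto h_w(q)$ is a
product chart around $y$.

For $q\in U'$, transport along $\gamma_w$ a slow path from $x$ to $q$,
using Proposition~\ref{pr:complete}. By Lemma~\ref{lem:closed} the
result joins $w$ to $h_w(q)$. By Proposition~\ref{pr:square} its norm is
bounded independently of $q$ and $w$. So the unstable plaques of our
product chart are accessible, with a common bound. By compactness of $M$
there are $r>0$ and $N$ such that any two points at unstable distance at
most $r$ are joined by a path of norm at most $N$. For closer points,
join their images under $f^n$ and apply $f^{-n}$. This proves (2).

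Suppose now that there is no non-empty accessible open set. Then
$\dim E^{uu}=1$, and the hypothesis of Lemma~\ref{lem:funnel} fails in
every chart. For a point $p$ with $|v(p)|<1$, let $P(p)$ be the set of
ends of all lifts from $p$. Two lifts of the same segment have the same
end, since otherwise together they would form a path as in
Lemma~\ref{lem:funnel}. So $P(p)$ is the graph of a function of $u$. For
the same reason, every slow path that starts on $P(p)$ and stays in the
region $|v|<2$ remains on $P(p)$.

It follows that two such graphs either coincide or are disjoint, and
that any two points of a graph are joined by a lift. In particular the
graphs are $1/10$-Lipschitz. They depend continuously on $p$, by
uniqueness and the Arzel\`a-Ascoli theorem. Hence they foliate a
neighborhood of the center of the chart.

Two nearby points lie on the same graph if and only if a short slow path
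joins them. This description does not involve the chart, so the graphs
are plaques of a foliation $\cQ$ satisfying (1) and (2). It is invariant
under $f$ and $\Gamma$, and under stable holonomy by
Lemma~\ref{lem:distortion}. The strong leaves are transverse to the
graphs by the bounds on the slopes.
\end{proof}

Since stable holonomy preserves $\cQ$, the local products of plaques of
$\cQ$ and stable plaques are plaques of a $C^0$ foliation $\cH$ of
$\wM$. It is invariant under $f$ and $\Gamma$. If $\cQ=W^u$, its only
leaf is $\wM$. Otherwise it has codimension one, and the strong leaves
are transverse to it.

\section{Product structure and growth}\label{s:growth}

\subsection{Leaves as products}

The next statement is a version, for slow paths, of the usual passage
from complete holonomy to a product decomposition, compare~\cite{bh}.

\begin{proposition}\label{pr:product}
If a leaf $H$ of $\cH$ is simply connected, then every leaf of $\cQ$ in
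$H$ meets every stable leaf in $H$ exactly once.
\end{proposition}

\begin{proof}
Let $x\in H$, $y\in\cQ(x)$, and $w\in W^s(x)$. Join $x$ to $y$ and to
$w$ by slow paths, and let $\Psi_x(y,w)$ be the fourth corner of the
rectangle given by Proposition~\ref{pr:complete}. By
Lemma~\ref{lem:closed} it does not depend on the paths. We show that
\[\Psi_x:\cQ(x)\times W^s(x)\arr H\]
is a covering map.

Let $p=\Psi_x(y,w)$. For $(y',w')$ near $(y,w)$, prolong the two paths
by short slow paths. Then $\Psi_x(y',w)$ is the image of $y'$ under the
stable holonomy from $y$ to $p$, and $\Psi_x(y,w')$ is the image of $w'$
under the unstable holonomy from $w$ to $p$. The point $\Psi_x(y',w')$
is the local product of these two points. So $\Psi_x$ is a local
homeomorphism.

Let $V\subset H$ be a connected product neighborhood, so small that
points of its plaques are joined by slow paths inside one product chart.
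Suppose that $p=\Psi_x(y,w)\in V$. Every point of $V$ is $\Psi_p(q,r)$,
where $q$ and $r$ are its projections to the $\cQ$-plaque and to the
stable plaque of $p$. Note that $y\in W^s(p)$ and $w\in\cQ(p)$. Gluing
four rectangles at the corner $p$, we get
\[\Psi_x\bigl(\Psi_p(q,y),\Psi_p(w,r)\bigr)=\Psi_p(q,r).\]
So a continuous section of $\Psi_x$ over $V$ passes through every point
of $\Psi_x^{-1}(V)$. The domain of $\Psi_x$ is Hausdorff and $V$ is
connected, so the images of these sections are open, and are disjoint or
equal. Hence $V$ is evenly covered.

As $H$ is connected and simply connected, $\Psi_x$ is a homeomorphism.
It maps $\cQ(x)\times\{w\}$ onto $\cQ(w)$ and $\{y\}\times W^s(x)$ onto
$W^s(y)$, because transport is reversible. The statement follows.
\end{proof}

\subsection{Growth of leaves}

Fix a finite regular atlas of $\cH$ on $M$, with each chart relatively
compact in a larger chart, and lift it to $\wM$. From now on
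\emph{plaque} means a plaque of this atlas. We take the charts so small
that any two points of a plaque are joined by a slow unstable path
followed by a slow stable path, both of norm at most a fixed number $N$.
By compactness there are $\rho>0$ and $K$ such that:
\begin{enumerate}
\item[(P1)] a path-connected subset of a leaf of diameter at most $\rho$
lies in a plaque;
\item[(P2)] a path-connected subset of a leaf that lies in the
$\rho$-neighborhood of a plaque meets at most $K$ plaques;
\item[(P3)] the image of a plaque under $f^{\pm1}$ meets at most $K$
plaques.
\end{enumerate}

\begin{proposition}\label{pr:growth}
The number of plaques reached from a given plaque by chains of $D$
plaques is at most $CD^c$.
\end{proposition}

\begin{proof}
Let $x$ be a point of the first plaque, and let $Z$ be the union of the
plaques reached. Every $p\in Z$ is the end of a path
$\sigma_1\gamma_1\cdots\sigma_D\gamma_D$ starting at $x$, where the
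$\sigma_i$ are unstable, the $\gamma_i$ are stable, and all have norm at
most $N$.

Place this path on a staircase in $[0,D]^2$, with $\sigma_i$ going from
$(i-1,i-1)$ to $(i,i-1)$, and $\gamma_i$ from $(i,i-1)$ to $(i,i)$. Fill
the unit squares by rectangles, in the order of their distance from the
staircase. At its turn each square has two adjacent sides that are
already defined and slow, so Proposition~\ref{pr:complete} applies. We
get a rectangle on $[0,D]^2$ that satisfies the hypothesis of
Proposition~\ref{pr:square}. Its bottom side followed by its right side
joins $x$ to $p$, and both sides have norm at most $L=C(DN)^\kappa$.

Let $Y$ be the union of the unstable paths of norm at most $L$ starting
at $x$. By Lemma~\ref{lem:lower} there is $n\le C\ln L+C$ such that
$f^{-n}$ shrinks unstable paths of coarse length at most $L$, and $f^n$
shrinks stable paths of coarse length at most $L$, to diameter at most
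$\rho/2$.

By (P1), the set $f^{-n}Y$ lies in one plaque. By (P3), $f^nY$ is
covered by $K^{2n}$ plaques. Every point of $f^nZ$ is joined to $f^nY$
by a stable path of diameter at most $\rho/2$. So, by (P1) and (P2),
$f^nZ$ is covered by $K^{2n+1}$ plaques. Then $Z$ is covered by
$K^{3n+1}$ plaques, and meets at most $K^{3n+2}$. This number is at most
$CD^c$.
\end{proof}

\section{The transverse measure}\label{s:measure}

\subsection{A flow permuting the leaves}

In this subsection $\cH$ has codimension one.

\begin{proposition}\label{pr:flow}
There are a continuous function $z:\wM\arr\R$ and a continuous flow
$\psi_t$ on $\wM$ such that:
\begin{enumerate}
\item the orbits of $\psi$ are the strong leaves, and
$z(\psi_tx)=z(x)+t$;
\item the level sets $H_t=z^{-1}(t)$ are the leaves of $\cH$, and are
simply connected;
\item the strong segment from $x$ to $\psi_tx$ has length at most
$C(1+|t|)$, and $|z(x)-z(y)|\le C(1+d(x,y))$.
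\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{pr:growth}, the leaves of the foliation induced by
$\cH$ on $M$ have polynomial growth. Let $\nu$ be the transverse measure
given by Theorem~\ref{th:plante}. Every leaf contains a stable leaf, so
it is dense in $M$. Hence $\nu$ has full support. It has no atoms, since
the orbit of an atom would put infinite mass on a compact transversal.

Short strong segments are transversals, so $\nu$ defines a measure on
every strong leaf. The measure of a strong segment of length $\eps$ is
positive and depends continuously on the segment. By compactness it lies
between two positive constants.

Orient $E^{uu}$ on $\wM$. In each chart $\nu$ is the increment of a
continuous function that is constant on plaques and strictly increasing
along strong leaves. Two such functions differ by a locally constant
function. As $\wM$ is simply connected, they can be glued into a
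function $z$, which maps every strong leaf homeomorphically onto $\R$.
Let $\psi_tx$ be the point of the strong leaf of $x$ where
$z=z(x)+t$. Then (1) and (3) hold.

The map $(x,s)\mapsto\psi_sx$ is a homeomorphism from $H_t\times\R$ to
$\wM$. So $H_t$ is connected and simply connected. Locally it is a
single plaque, hence it is a leaf.
\end{proof}

\begin{lemma}\label{lem:psi}
For every plaque $P$, every $T\ge 1$, and $|t|\le T$, the set
$\psi_t(P)$ meets at most $CT^c$ plaques.
\end{lemma}

\begin{proof}
The strong segments from $x$ to $\psi_tx$ have length at most $CT$ for
all $x$. Choose $n\le C\ln T+C$ such that their images under $f^{-n}$
have length less than $\rho$. The map $g=f^{-n}\psi_tf^n$ takes leaves
of $\cH$ to leaves of $\cH$, and moves every point by less than $\rho$.
By (P2), the image of a plaque under $g$ meets at most $K$ plaques. Now
write $\psi_t=f^ngf^{-n}$ and apply (P3).
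\end{proof}

This lemma is what replaces an upper bound on $E^{uu}$. The measure
keeps the strong segments between two leaves of comparable length
everywhere, so one iterate of $f^{-1}$, of order $\ln T$, shrinks all of
them at once.

\subsection{The main theorem}

\begin{theorem}\label{th:general}
A transitive Anosov diffeomorphism satisfying \textup{(A1)--(A4)} has
global product structure, and $\pi_1(M)$ has polynomial growth.
Consequently, it is topologically conjugate to a hyperbolic affine
automorphism of an infra-nilmanifold.
\end{theorem}

\begin{proof}
Suppose that $\cQ=W^u$. Then $\wM$ is a leaf of $\cH$, and
Proposition~\ref{pr:product} gives global product structure. The plaques
are the lifts of finitely many small open sets covering $M$, so
Proposition~\ref{pr:growth} says that $\Gamma$ has polynomial growth.

Suppose now that $\cH$ has codimension one. Let $S$ be a stable leaf and
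$U$ an unstable leaf. The leaf $S$ lies in some $H_t$. The leaf $U$ is
invariant under $\psi$, so it is homeomorphic to $(U\cap H_t)\times\R$.
Thus $U\cap H_t$ is connected. Locally it is a plaque of $\cQ$, so it is
one leaf of $\cQ$. By Proposition~\ref{pr:product} it meets $S$ exactly
once. This is global product structure.

To estimate the growth, let $x\in H_0$ and $D\ge 1$. Let
$\pi(p)=\psi_{-z(p)}p$ be the projection to $H_0$. Suppose that
$d(x,p)\le D$, and cut a shortest path from $x$ to $p$ into at most $CD$
pieces of small fixed diameter. Along this path $|z|\le CD$. Each piece
can be slid along strong leaves into a plaque $P$ that meets it. So its
projection lies in the connected set $\pi(P)=\psi_{-z(P)}(P)$, which
meets at most $CD^c$ plaques by Lemma~\ref{lem:psi}.

Therefore $\pi(p)$ is reached from $x$ by a chain of at most $CD^{c+1}$
plaques. By Proposition~\ref{pr:growth}, the projection of the ball
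$B(x,D)$ is covered by polynomially many plaques $P'$. The ball itself
is covered by the sets $\psi_{[j,j+1]}(P')$, where $j\in\Z$ and
$|j|\le CD$. By Lemma~\ref{lem:psi}, each $\psi_j(P')$ is covered by
polynomially many plaques. For every plaque $P$, the set
$\psi_{[0,1]}(P)$ has diameter at most $C$. So $B(x,D)$ is covered by
polynomially many sets of bounded diameter, and $\Gamma$ has polynomial
growth.

In both cases Theorem~\ref{th:known} finishes the proof.
\end{proof}

Theorem~\ref{th:main} follows, since its hypotheses imply (A1)--(A4).

\begin{examp}\label{ex:heis}
The following variation on the Borel-Smale example (see~\cite{smale},
and compare~\cite{dere}) shows that non-toral maps occur already in
codimension two.

Let $\mathcal{O}=\Z[\sqrt2]$ and $\lambda=1+\sqrt2$. Consider the group
$\mathcal{O}^2\times\mathcal{O}$ with the product
\[(v,c)(v',c')=\bigl(v+v',\,c+c'+\det(v,v')\bigr).\]
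The two real embeddings of $\mathcal{O}$ make it a cocompact lattice in
the product of two real Heisenberg groups. Let $A\in GL_2(\mathcal{O})$
be the companion matrix of $X^2-\lambda^kX+\lambda$. The map
$(v,c)\mapsto(Av,\lambda c)$ induces an automorphism $f$ of the
corresponding six-dimensional nilmanifold.

For large $k$, the logarithms to the base $\lambda$ of the absolute
values of its eigenvalues are, up to errors tending to zero,
\[k,\quad 1,\quad -\tfrac12,\quad -\tfrac12,\quad -1,\quad 1-k.\]
So $f$ is Anosov of codimension two, and the second exponent is exactly
$1$. If $a_1$ has to bound all of $E^u$, then the left-hand side
of~\eqref{eq:pinch} is at most about $\frac1k+\frac1{2(k-1)}$, which
tends to zero. In Theorem~\ref{th:main} we can take
$a_0=a_1=\ln\lambda$, so its hypotheses hold for $f$ and for all
$C^1$-close diffeomorphisms. The theorem shows that these rates force a
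transitive map to be algebraic, up to conjugacy, on any manifold.
\end{examp}

\end{document}
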